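\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\tU}{\widetilde U}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ord}{Ord}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{Global Charts for Affine Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every complex affine variety with quotient singularities is the quotient of a smooth affine variety by a finite group. This answers a question of Fulton in the affine case. We also prove the corresponding statement for ineffective orbifolds.
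\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the passage from an atlas to a single chart. An orbifold is assembled from local quotients $\tU/G$, where the finite group varies from chart to chart. When the actions are not effective, the assembly also involves the bimodules of abstract embeddings introduced by Pronk, Scull and Tommasini~\cite{PST}. One would like to replace all of these data by one group acting on one manifold. If compact Lie groups are allowed, Pardon~\cite{Pa} showed that this can be done for smooth orbifolds of bounded isotropy, following work of Henriques and Metzler~\cite{HM}. A chart, however, has a finite group.

An orbifold need not be a quotient by a finite group, but its underlying space may still be one, because that space does not see reflections. Fulton asked whether every algebraic variety with quotient singularities is the quotient of a smooth variety by a finite group~\cite[Question~1.1]{GS}. We prove that the answer is yes for complex affine varieties, with no restriction on the dimension, the isotropy groups or the singular locus. In algebraic terms: \emph{a finitely generated $\CC$-domain has quotient singularities if and only if it is the ring of invariants of a finite group acting on a smooth $\CC$-domain.}

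There are two further consequences. First, the proof treats ineffective orbifolds on the same footing. Once reflections have been added, the ineffective structure of an affine orbifold comes from a single extension of finite groups. Second, every quasi-projective variety with quotient singularities becomes a finite quotient on passing to a bundle of affine spaces over it. This is our only claim about varieties that are not affine.

\subsection{Organization}
Section~\ref{S:motivation} reviews earlier work and states the results. Section~\ref{S:background} collects facts about finite covers and henselian neighbourhoods, and Section~\ref{S:curves} introduces marked curves, our main tool. In Section~\ref{S:moving} we move an arbitrary cover into a marked curve. In Section~\ref{S:unif} we build a cover over which the charts of an orbifold merge into one. Section~\ref{S:quotients} combines the two constructions.

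\section{Motivation: Local Charts and Global Quotients}\label{S:motivation}

By an \emph{orbifold} we mean a smooth, separated, connected Deligne--Mumford stack $\cX$ of finite type over $\CC$. Its underlying space is its coarse moduli space $X$, and we call $\cX$ \emph{affine} if $X$ is affine. In the analytic topology $\cX$ is presented by a proper \'etale groupoid, and hence by an atlas in the sense of~\cite{PST}.

\subsection{Effective Orbifolds}
Every variety $X$ with quotient singularities underlies an effective orbifold~\cite[Proposition~2.8]{Vi}. Two weaker forms of Fulton's question are known to have positive answers. Edidin, Hassett, Kresch and Vistoli~\cite{EHKV} showed that $X$ is the quotient of a smooth space by a linear algebraic group. Kresch and Vistoli~\cite{KV} showed that a quasi-projective $X$ receives a finite surjection from a smooth variety. Their surjection need not be Galois, and nothing in its construction makes the Galois closure smooth.

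The closest earlier result on the question itself is due to Geraschenko and Satriano~\cite[Theorem~1.2]{GS}. They answer it for quasi-projective varieties that are quotients of smooth varieties by tori. This hypothesis says that the isotropy groups are abelian and that global Weil divisors generate the class groups of all complete local rings. Both conditions can fail for affine surfaces.

\subsection{Ineffective Orbifolds}
If a finite group $\Gamma$ acts on a smooth connected variety $Y$ with kernel $K$, then the ineffective structure of $[Y/\Gamma]$ is determined by the extension $1\to K\to\Gamma\to\Gamma/K\to1$. Some affine orbifolds have this form and others do not.

\begin{exa}\label{E:two}
Let $S_3$ act on $\CC^*$ by multiplication by the sign. The quotient is a completely ineffective orbifold whose isotropy group $\ZZ/3$ is inverted by a loop around the origin. It is a complex version of the twisted circle in~\cite[Example~2.1]{PST}.

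Now let $n\ge2$, and let $t\in\CC^*$ act on $SL_2(\CC)$ through multiplication by $\mathrm{diag}(t^n,t^{-n})$. The quotient is a completely ineffective orbifold with isotropy $\ZZ/n$ on an affine quadric. It is simply connected, so it is not of the form $[Y/\Gamma]$.
\end{exa}

Fulton's question for ineffective orbifolds must therefore allow reflections as well. It is posed in this form in~\cite[Remark~1.5]{GS}, which asks whether $\cX$ is a relative coarse space of some $[Y/\Gamma]$.

\subsection{Goal of the Paper}
Our aim is to prove the following.

\begin{thm}\label{T:main}
Let $\cX$ be an affine orbifold, effective or not, with underlying variety $X$. There are a smooth connected affine variety $Y$, a finite group $\Gamma$ acting on $Y$, and a morphism $[Y/\Gamma]\to\cX$ with the following properties.
\begin{enumerate}
\item It induces an isomorphism $Y/\Gamma\cong X$.
\item It is an isomorphism over a dense open subset of $X$.
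\item Over a small chart $(\tU,G)$ around any point of $\cX$, it is given by a chart $(\tU',G\times R)$, where $R$ is a product of symmetric groups and $\tU'/R=\tU$.
\end{enumerate}
\end{thm}

\begin{cor}\label{C:main}
Let $X$ be a complex variety with quotient singularities. If $X$ is affine, it is the quotient of a smooth affine variety by a finite group. If $X$ is quasi-projective, the total space of some bundle of affine spaces over $X$ is such a quotient.
\end{cor}

The source of smooth Galois covers is simple. If $Z$ is a general finite divisor in a smooth family of curves over $X$, then ordering the points in the fibres of $Z$ creates no new singularities. So it is enough to find a suitable family of curves over which $\cX$ has a finite \'etale cover by a scheme. Most of the paper is spent constructing this family.

\section{Background: Covers and Neighbourhoods}\label{S:background}

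Schemes are separated and of finite type over $\CC$, apart from henselizations and schemes of finite type over them. We write $V(f)$ for a zero scheme and $D(f)$ for its complement. Subscripts denote base change.

\subsection{Covers}

\begin{dfn}
A \emph{cover} is a finite, flat, surjective morphism that is a local complete intersection.
\end{dfn}

Covers are stable under composition and base change. If $M\to T$ is smooth of relative dimension $r$, and $Z\subseteq M$ is locally cut out by $r$ equations and is finite and surjective over $T$, then $Z\to T$ is a cover. A cover $p\colon Z\to T$ of affine schemes has a \emph{tangent class}
\[
\tau_p=[T_{M/T}|_Z]-[N_{Z/M}]\in K_0(Z),
\]
computed from any closed embedding in a smooth $T$-scheme $M$. It has rank zero, commutes with base change, and satisfies $\tau_{pq}=\tau_q+q^*\tau_p$.

We use two consequences of the finiteness of the $\gamma$-filtration~\cite[Chapters III and V]{FL}. If $Z$ is affine of dimension $d$, then any product of $d+1$ classes of rank zero in $K_0(Z)$ vanishes, and the Adams operations $\psi^k$, $k\ge1$, are bijective on $K_0(Z)\otimes\QQ$.

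The next lemma is a form of the slicing argument in~\cite{KV}.

\begin{lem}\label{L:slice}
Let $T$ be affine, and let $M\subseteq\PP^n_T$ be closed with fibres of dimension at most $j$, where $j\geq1$. Let $F$ be a form over $\cO(T)$ of positive degree $d\ge\dim T$. For a general form $F'$ of degree $d$ over $\CC$, the fibres of $M\cap V(F+F')$ have dimension at most $j-1$.
\end{lem}

\begin{proof}
Containing a given irreducible variety of positive dimension imposes at least $d+1$ independent conditions on forms of degree $d$. So the $F'$ that fail over a given point of $T$ have codimension greater than $\dim T$.
\end{proof}

\subsection{Henselian Neighbourhoods}
An \emph{\'etale neighbourhood} of a closed subscheme $T_0$ of an affine scheme $T$ is an affine \'etale $T$-scheme that is an isomorphism over $T_0$. The limit of these is the henselization $T^h$. Objects and morphisms of finite presentation over $T^h$ are defined over some \'etale neighbourhood. Every closed point of $T^h$ lies in $T_0$. We need three further facts.

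\begin{itemize}
\item[(H1)] If $Z\to T^h$ is proper, then finite \'etale $Z$-schemes are equivalent, by restriction, to finite \'etale $Z_{T_0}$-schemes~\cite[Tag 0GS2]{St}. In particular, open and closed subsets lift.
\item[(H2)] If $Z\to T^h$ is affine of finite type and $Z_{T_0}$ is finite over $T_0$, then $Z_{T_0}$ lies in an open and closed subscheme of $Z$ that is finite over $T^h$. This follows from Zariski's Main Theorem and (H1).
\item[(H3)] Objects that satisfy \'etale descent can be glued from objects on $T\smallsetminus T_0$ and on $T^h$, together with an isomorphism on the \emph{punctured henselization} $T^h\smallsetminus T_0$. The same holds after restricting to an open subset of $T$~\cite{Ry}. We apply this only to objects of finite presentation.
\end{itemize}

The following rescaling argument is familiar from Quillen patching~\cite{Q}.

\begin{lem}\label{L:hensel}
Let $g\in A$, let $A^h$ be the henselization of $A$ along $g$, and let $B$ be an \'etale neighbourhood of the zero section in the affine line over $A[1/g]$. For $n$ large, every $c\in g^nA^h$ lifts to an $A^h[1/g]$-point of $B$.
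\end{lem}

\begin{proof}
Write $\cO(B)=A[1/g][t,y_1,\dots,y_k]/(e_1,\dots,e_k)$, with invertible Jacobian in the $y_i$. After translating the $y_i$ and changing the equations linearly, we have $e_i=y_i+c_it+(\text{terms of order at least }2)$. For $\nu$ large,
\[
g^{-\nu}e_i(g^{2\nu}t',g^\nu y')=y_i'+g\,e_i'(t',y'),
\]
where $e_i'$ has coefficients in $A$. By Hensel's lemma these equations have a solution in $A^h$ for every $t'\in A^h$. Take $n\ge2\nu$.
\end{proof}

\subsection{Uniformizations}
Until Section~\ref{S:quotients}, $\cX$ is any separated Deligne--Mumford stack of finite type over $\CC$ with affine coarse space $X$. It need not be smooth. Near a point $x$ with isotropy group $G_x$, the stack is \'etale locally on $X$ the quotient of an affine scheme by $G_x$, and the coarse space commutes with base change~\cite[Sections 2.2 and 2.3]{AV}. Fix a common multiple $N$ of the orders of the groups $G_x$.

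\begin{dfn}
A \emph{uniformization} over an $X$-scheme $T$ is a representable finite \'etale morphism to $\cX_T=\cX\times_XT$, of degree $N$, on whose fibres the isotropy groups act freely.
\end{dfn}

The source of a uniformization has trivial isotropy and is proper and quasi-finite over $T$. It is therefore a scheme, finite over $T$. Uniformizations pull back along all morphisms of $X$-schemes.

\begin{lem}\label{L:unif}
\begin{enumerate}
\item Uniformizations exist \'etale locally on $X$.
\item They satisfy descent along \'etale surjections and along finite surjections. In particular, they are insensitive to nilpotents and can be glued along closed subsets.
\item If $Z\to T^h$ is proper, then uniformizations over $Z$ are equivalent, by restriction, to uniformizations over $Z_{T_0}$.
\item If the order of the isotropy is locally constant on $T$, then any two uniformizations over $T$ become isomorphic on a torsor over $T$ under some finite group.
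\end{enumerate}
\end{lem}

\begin{proof}
For (1), take $N/|G_x|$ copies of a chart. Part (2) is descent for finite \'etale morphisms~\cite[IX.4.7]{SGA1}.

For (3), choose a finite surjection $S\to\cX$ from a scheme~\cite[Theorem~2.7]{EHKV}. The fibre powers of $S$ over $\cX$ are finite over $X$, so their base changes to $Z$ are proper over $T^h$. By (H1) and descent, $\cX_Z$ and $\cX_{Z_{T_0}}$ have the same finite \'etale covers. The locus where the isotropy does not act freely is closed, and so is its image in $T^h$. If that image misses $T_0$, it is empty.

Under the hypothesis of (4), the reduction of $\cX_T$ is \'etale locally $T_{\mathrm{red}}\times BG$. A uniformization is then a locally constant family of free $G$-sets with $N$ elements. So the isomorphisms between two of them form a finite \'etale surjective $T$-scheme, which is dominated by a torsor.
\end{proof}

\section{Marked Curves}\label{S:curves}

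In this section and the next, $T=\Spec A$ is affine.

\subsection{Definition and Ordering Covers}

\begin{dfn}
A \emph{marked curve} over $T$ is a smooth $T$-scheme $C$ of relative dimension one, together with a finite surjective $T$-morphism $\varphi\colon C\to\bA^1_T$.
\end{dfn}

Every component of a fibre of $C\to T$ maps onto $\bA^1$. Hence $Z=V(\varphi)$ is a cover of $T$ that meets all of these components. If $Z$ has degree $k$, its \emph{ordering cover} is
\[
\Ord(Z)=\{(p_1,\dots,p_k)\ :\ p_1+\dots+p_k=Z\text{ as divisors}\}.
\]
(If the degree varies, we treat the components of $T$ separately.) This is a cover of $T$, since it is obtained by choosing $p_1\in Z$, then $p_2\in Z-p_1$, and so on. It is a base change of the quotient map from the $k$th fibre power of $C$ to the $k$th symmetric power. As the characteristic is zero, $\Ord(Z)/S_k=T$.

\subsection{Finite Maps to Affine Space}
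We next show how to perturb finite maps and how to produce them.

\begin{lem}\label{L:perturb}
Let $(\varphi_1,\dots,\varphi_r)\colon S\to\bA^r_T$ be finite, and let $\cF\subseteq\cO(S)$ be a finitely generated $A$-submodule. For $m$ large, the map $(\varphi_1^m+h_1,\dots,\varphi_r^m+h_r)$ is finite for all $h_i\in\cF$.
\end{lem}

\begin{proof}
Let the $b_j$ be finitely many generators of $\cO(S)$ as an $A[\varphi]$-module, and let $M_k$ be the $A$-span of the $\varphi^\alpha b_j$ with $|\alpha|\le k$. There is a $c$ with $\cF M_k\subseteq M_{k+c}$ for all $k$. If $m>c$ and $\alpha_i\ge m$, then
\[
\varphi^\alpha b_j\in(\varphi_i^m+h_i)M_{|\alpha|-m}+M_{|\alpha|-1}.
\]
By induction on $|\alpha|$, the $\varphi^\alpha b_j$ with all $\alpha_i<m$ generate $\cO(S)$ as a module over the ring generated by $A$ and the new functions.
\end{proof}

Given an affine $T$-scheme $S$, we fix a closed embedding in an affine space over $T$ and write $\cF_\ell$ for the $\CC$-span of the monomials of degree less than $\ell$. This space surjects onto the functions on any subscheme of length at most $\ell$ in a closed fibre. By Nakayama's lemma,
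\begin{equation}\label{E:interp}
A\cF_\ell\longrightarrow\cO(Z)\quad\text{is surjective}
\end{equation}
whenever $Z\subseteq S$ is closed and finite over $T$, with fibres of length at most $\ell$.

The proof of the next lemma is the semiampleness argument of Zariski and Fujita~\cite{Fu}.

\begin{lem}\label{L:trick}
Let $S$ be an affine $T$-scheme, and let $f\in\cO(S)$ be a non-zero-divisor with $V(f)$ finite over $T$. There are an affine open neighbourhood $S'$ of $V(f)$ and a finite morphism $\varphi\colon S'\to\bA^1_T$ such that $\varphi$ is a unit multiple of a positive power of $f$.
\end{lem}

\begin{proof}
Embed $S$ as an open subscheme of a projective $T$-scheme $\overline S$, and let $\mathcal I$ be the ideal of the complement. Then $Z=V(f)$ is an effective Cartier divisor on $\overline S$ that misses the complement and has trivial normal bundle. This gives exact sequences
\[
0\to\mathcal I((m-1)Z)\to\mathcal I(mZ)\to\cO_Z\to0 .
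\]
Since $Z$ is affine, the maps $H^1(\mathcal I((m-1)Z))\to H^1(\mathcal I(mZ))$ are surjective. These are finitely generated $A$-modules, so the maps are bijective for $m$ large. For such $m$ there is a section $\gamma$ of $\mathcal I(mZ)$ that is nowhere zero on $Z$.

The sections $1$ and $\gamma$ of $\cO(mZ)$ define a proper morphism $\overline S\to\PP^1_T$. On $S$ write $\gamma=e/f^m$. The locus where $\gamma\neq0$ is $S'=D(e)\subseteq S$. So $\varphi=f^m/e\colon S'\to\bA^1_T$ is proper and affine, and hence finite.
\end{proof}

\begin{lem}\label{L:finite}
Let $S\to T$ be affine and smooth of relative dimension $r$, and suppose that $Z=V(f_1,\dots,f_r)$ is finite over $T$. Then some \'etale neighbourhood of $Z$ in $S$ admits a finite $T$-morphism to $\bA^r_T$.
\end{lem}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Shrinking $S$ around $Z$, we may assume that $(f_1,\dots,f_r)\colon S\to\bA^r_T$ is quasi-finite. It is then flat, so $f_r$ is a non-zero-divisor.

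Map $S$ to $\bA^{r-1}_T$ by $(f_1,\dots,f_{r-1})$. The part of $V(f_r)$ over the zero section is $Z$. By (H2) there is an \'etale neighbourhood $B$ of the zero section such that $Z$ lies in an open and closed part of $V(f_r)_B$ that is finite over $B$. Shrink $S_B$ to an affine neighbourhood of this part that misses the rest of $V(f_r)_B$. Lemma~\ref{L:trick} now gives an open $S'\subseteq S_B$ that contains $Z$ and is finite over $\bA^1_B$. By induction, the zero section has an \'etale neighbourhood $B'\to B$ that is finite over $\bA^{r-1}_T$. Take $S'\times_BB'$.
\end{proof}

\section{Constructing a Marked Curve from a Cover}\label{S:moving}

The aim of this section is the following result.

\begin{thm}\label{T:moving}
Let $T$ be an affine $X$-scheme and $V\subseteq T$ a closed subscheme. Suppose that there is a uniformization over some cover of $V$. Then there are a marked curve $C$ over $T$ and an open and closed subscheme $C'\subseteq C_V$ that surjects onto $V$ and carries a uniformization.
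\end{thm}

We first make the tangent class of the cover vanish. The cover is then a complete intersection in a smooth $T$-scheme, and we lower the dimension of that scheme one step at a time.

\subsection{Trivializing the Tangent Class}
Finite complete intersections in \'etale neighbourhoods are Voevodsky's framed correspondences. Their relation to covers with trivial tangent class is studied in~\cite{EHKSY}. The argument below uses the root covers of Bloch and Gieseker~\cite{BG}, and it uses the classes $L-L^2$ as Adams does in~\cite{Ad}.

\begin{prop}\label{P:frame}
For every cover $Z\to T$ there is a cover $Z'\to Z$ such that the tangent class of $Z'\to T$ is zero.
\end{prop}

\begin{proof}
Call a class $\xi\in K_0(Z)$ \emph{realizable} if $\tau_p=p^*\xi$ for some cover $p$ of $Z$. It suffices to show that every class of rank zero on an affine scheme is realizable. We use three observations.
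\begin{enumerate}
\item[(a)] Sums of realizable classes are realizable, by taking fibre products.
\item[(b)] If $p$ is a cover and $p^*\xi-\tau_p$ is realizable, then so is $\xi$, by composition.
\item[(c)] For a line bundle $L$, the class $L-L^2$ is realized by the first infinitesimal neighbourhood of the zero section of $L$.
\end{enumerate}

Write $\xi=[E]-\operatorname{rank}E$, and choose $E'$ with $E\oplus E'\cong\cO^n$. The product of the full flag bundles of $E$ and $E'$ carries line bundles $L_1,\dots,L_n$. Its relative tangent class is a sum of Laurent monomials in the $L_i$, and one such monomial is relatively very ample. By Lemma~\ref{L:slice} it contains a complete intersection, for a power of that monomial, which is a cover of $Z$. By (b), we may therefore assume that
\[
\xi=\theta(L_1,\dots,L_n),\qquad L_1\oplus\dots\oplus L_n\cong\cO^n,
\]
where $\theta$ is an integral Laurent polynomial with $\theta(1,\dots,1)=0$.

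Let $d=\dim Z$. Let $\Lambda$ be the quotient of $\ZZ[x_1^{\pm1},\dots,x_n^{\pm1}]$ by the $(d+1)$st power of the augmentation ideal, and let $I\subseteq\Lambda$ be the image of that ideal. Elements of $\Lambda$ can be evaluated at line bundles on any cover of $Z$. The group $I$ is finitely generated, and $1-\psi^2$ acts on $I^j/I^{j+1}$ as $1-2^j$. So $eI\subseteq(1-\psi^2)I$ for some $e\ge1$. Since $I/eI$ is finite, there is a $k\ge1$ with $x_i^k\equiv1$ modulo $eI$ for all $i$. Then $\psi^kI\subseteq eI$.

Generate each $L_i$ by $c$ sections, where $c$ is a multiple of $e$. Pull back the coordinatewise $k$th power map of $\PP^{c-1}$ along each of the resulting maps $Z\to\PP^{c-1}$, and let $q$ be the fibre product of these covers. Its source carries line bundles $M_i$ with $M_i^k=q^*L_i$, and $\tau_q=c\sum_i(M_i-M_i^k)$. Thus $q^*\xi-\tau_q$ is the value at $(M_i)$ of
\[
\psi^k\theta-c\sum_i(x_i-x_i^k)\ \in\ eI\ \subseteq\ (1-\psi^2)I .
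\]
It is therefore an integral combination of classes $\eta=\mu-\mu^2$, where $\mu$ is a Laurent monomial in the $M_i$.

Each $\eta$ is realizable by (c), so it remains to realize $-\eta$. Let $\sigma$ be the sum of the $n!$ classes obtained from $\eta$ by permuting the $M_i$. Then $\psi^k\sigma$ is a symmetric Laurent polynomial in the $q^*L_i$ of rank zero. It vanishes, because $\bigoplus L_i$ is trivial. Hence $b\sigma=0$ for some $b\ge1$, and $-\eta=b\sigma-\eta$ is a sum of classes of type (c).
\end{proof}

\subsection{Lowering the Relative Dimension}
A general hypersurface in a smooth $T$-scheme has singular fibres, so Bertini's theorem does not lower the dimension. We instead prescribe a derivative of one equation, in the spirit of the removal of singularities of Gromov and Eliashberg~\cite[Section 2.1]{Gr}.

\begin{prop}\label{P:lower}
Let $S\to T$ be affine and smooth of relative dimension $r\ge1$, with free relative tangent bundle. Suppose that $Z=V(f_1,\dots,f_r)$ is finite and surjective over $T$. Then there are a marked curve $C$ over $T$ and a $T$-morphism $C\to S$ whose image meets every connected component of a closed fibre of $S$ that meets $Z$.
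\end{prop}

\begin{proof}
By Lemma~\ref{L:finite} we may replace $S$ by an \'etale neighbourhood of $Z$ with a finite map $(\varphi_1,\dots,\varphi_r)$ to $\bA^r_T$. Any such finite map sends every component of every fibre onto $\bA^r$. If $r=1$ we are done, so let $r\ge2$. Let $\delta$ and $\delta'$ be the first two members of a basis of relative vector fields.

\emph{Step 1: the first $r-1$ equations.} We choose $P_1,\dots,P_{r-1}$ such that the map $(P_1,\dots,P_{r-1},\varphi_r)$ is finite and the common zero scheme of all the $P_i$ and $\delta P_i$ is quasi-finite over $T$.

Put $k=\dim T+1$, and take $\ell_0$ so large that $\cF_{\ell_0}$ realizes arbitrary $2$-jets at any $k$ points of a fibre. Let $P_i=\varphi_i^{m_0}+h_i$, with $m_0$ large and $h_i\in\cF_{\ell_0}$ general. The finiteness follows from Lemma~\ref{L:perturb}, applied with $h_r=0$.

Suppose that all $P_i$ and $\delta P_i$ vanish on a curve in a fibre. If $r\ge3$, each point of the curve imposes $2(r-1)\ge r+1$ independent linear conditions on the jets of the $P_i$. If $r=2$, then at a smooth point of the curve either $\delta$ is tangent to it and $\delta^2P_1=0$, or $\delta$ is transverse to it and $\delta'P_1=0$. Again there are $r+1$ conditions. But the $k$-tuples of distinct points in a fibre depend on at most $\dim T+kr<k(r+1)$ parameters. So no such curve exists for general $h_i$.

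\emph{Step 2: the last equation.} Let $J_j$ be the ideal generated by the $\delta^aP_i$ with $0\le a\le j$. By Step 1, the fibres of $V(J_1)$ have length at most some $\ell$. If a point lay in every $V(J_j)$, the integral curve of $\delta$ through it would lie in a fibre of $V(J_1)$. Hence $J_{j_0}=(1)$ for some $j_0\geq1$. Put
\[
\cF=\sum_{i}\sum_{j\le j_0}A\cF_\ell\cdot\delta^jP_i .
\]
By Lemma~\ref{L:perturb}, applied over the base $\bA^{r-1}_T$, we can fix $m$ so that $(P_1,\dots,P_{r-1},f)$ is finite for every $f\in\varphi_r^m+\cF$. We claim that for each $j$ with $1\le j\le j_0$ there is such an $f$ with
\begin{equation}\label{E:delta}
\delta f\equiv1\pmod{(f)+J_j}.
\end{equation}

For $j=j_0$ there is nothing to prove. Suppose that $f$ works for $j+1$. Then there are functions $u_i$ with
\[
\delta f+\sum_iu_i\,\delta^{j+1}P_i\equiv1\pmod{(f)+J_j}.
\]
The scheme defined by $(f)+J_j$ is finite over $T$ and lies in $V(J_1)$. So by \eqref{E:interp} we may take $u_i\in A\cF_\ell$. Put $f'=f+\sum_iu_i\,\delta^jP_i$, which again lies in $\varphi_r^m+\cF$. Then $(f')+J_j=(f)+J_j$, and
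\[
\delta f'\equiv\delta f+\sum_iu_i\,\delta^{j+1}P_i\pmod{J_j}.
\]
Thus $f'$ works for $j$, and the claim follows by descending induction.

\emph{Step 3: the hypersurface.} Take $f$ satisfying \eqref{E:delta} for $j=1$, and let $Z_1=V(P_1,\dots,P_{r-1},f)$. This scheme is finite over $T$ and meets every component of every fibre of $S$. There are functions $c_i$ with $\delta f+\sum c_i\,\delta P_i=1$ on $Z_1$. So $\tilde f=f+\sum c_iP_i$ satisfies $\delta\tilde f=1$ on $Z_1$. The scheme
\[
S_1=V(\tilde f)\cap D(\delta\tilde f)
\]
is affine and smooth over $T$ of relative dimension $r-1$. Its relative tangent bundle is the restriction of $T_{S/T}/\cO\delta$, which is free. It contains $Z_1$ as the zero scheme of $P_1,\dots,P_{r-1}$. Induction on $r$, applied to $Z_1\subseteq S_1$, finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:moving}]
By Proposition~\ref{P:frame} there is a cover $Z'\to V$ with zero tangent class that carries a uniformization. Embed it in $\bA^r_V$, with coordinates $y_i$ and ideal $J$. The module $J/J^2$ is stably free, so after increasing $r$ it has a basis represented by polynomials $e_1,\dots,e_r$. Choose monic polynomials $Q_i(y_i)\in J$, and put $f_i=Q_i^m+e_i$, where $m\ge2$ exceeds the degrees of all the $e_j$. The $f_i$ generate $J/J^2$, so $Z'$ is open and closed in their zero scheme.

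Lift the coefficients of the $Q_i$ and $e_i$ to $A$, keeping the degrees and keeping the $Q_i$ monic. The lifted $f_i$ have no common zero at infinity. So their zero scheme $Z\subseteq\bA^r_T$ is finite and surjective over $T$, and $Z'$ is open and closed in $Z_V$.

Apply (H1) and Lemma~\ref{L:unif}(3) to the part over $V$ of the henselization of $\bA^r_T$ along $Z$. We obtain an \'etale neighbourhood $S$ of $Z$ and an open and closed subscheme $S'\subseteq S_V$ that contains $Z'$ and carries a uniformization. Take $C\to S$ as in Proposition~\ref{P:lower}, and let $C'$ be the preimage of $S'$. Each closed fibre of $S'\to V$ contains a component of a fibre of $S$ that meets $Z$. Hence $C'$ surjects onto $V$.
\end{proof}

\section{Constructing a Uniformization from Local Charts}\label{S:unif}

We now supply the hypothesis of Theorem~\ref{T:moving}.

\begin{thm}\label{T:cover}
Every affine $X$-scheme $T$ has a cover that carries a uniformization.
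\end{thm}

The proof is by induction on the dimension. We find uniformizations on a dense open set and near its complement, and then patch them together.

\subsection{Extending from a Closed Subscheme}

\begin{prop}\label{P:closed}
Let $T=\Spec A$ be an $X$-scheme, let $V=V(I)$ be closed in $T$, and suppose that some cover of $V$ carries a uniformization. Then there is a cover $T'\to T$ such that $T'_V$ is a finite disjoint union of closed sets, each having a Zariski neighbourhood in $T'$ that carries a uniformization.
\end{prop}

\begin{proof}
Take $(C,\varphi)$ and $C'$ as in Theorem~\ref{T:moving}, and form $\Ord(V(\varphi))$. Its part over $V$ is covered by the open and closed sets $\{p_i\in C'\}$, so that part carries a uniformization. Replacing $T$ by this cover, we may assume that $V$ carries one. By Lemma~\ref{L:unif}(3), so does an \'etale neighbourhood $T_1$ of $V$.

By Zariski's Main Theorem, $T_1$ is open in a finite $T$-scheme $\Spec B$, and $B/IB=A/I\times B'$. Let $e\in B$ lift $(1,0)$. Complete $e$ to a system of generators $e,b_1,\dots,b_n$ of the $A$-module $B$, with each $b_j$ mapping into $B'$. Multiplication by $e$ is described by a matrix congruent to $\mathrm{diag}(1,0,\dots,0)$ modulo $I$. So $e$ is a root of a monic polynomial $Q\equiv t^n(t-1)\pmod I$.

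The scheme $V(Q)\subseteq\bA^1_T$ is \'etale over $T$ along the subscheme $V(I,t-1)$. The finite map $e\colon\Spec B\to V(Q)$ is an isomorphism over this subscheme, whose preimage is $V\subseteq T_1$. Over a neighbourhood of it, the map is therefore an \'etale closed immersion, and hence an open immersion. So a Zariski neighbourhood $\Omega$ of $V(I,t-1)$ in $V(Q)$ lifts to $T_1$ and carries a uniformization.

Let $T'=\Ord(V(Q))$. At each point of $T'_V$ exactly one of the roots $p_i$ equals $1$. The sets $\{p_i=1\}\cap T'_V$ and their neighbourhoods $p_i^{-1}(\Omega)$ are as required.
\end{proof}

\subsection{Patching}
Two uniformizations need not be isomorphic where both are defined. We join them along a degenerate conic and then smooth the conic. This is a version of Harbater's patching~\cite{Ha}; compare the construction of Galois covers with a prescribed fibre in~\cite{CT}. The first step is the Godeaux--Serre construction~\cite{Se}.

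\begin{prop}\label{P:patch}
Let $T=\Spec A$ be an $X$-scheme, let $a+b=1$ in $A$, and suppose that the order of the isotropy is locally constant on $U=D(ab)$. Let $s_0$ and $s_1$ be uniformizations over $U$. Then there are a cover $Z\to T$ and a uniformization over $Z_U$ that is isomorphic to $s_0$ on the punctured henselization of $Z$ along $V(a)$, and to $s_1$ on the punctured henselization along $V(b)$.
\end{prop}

\begin{proof}
Put $g=ab$. The henselization along $V(g)$ is the disjoint union of those along $V(a)$ and $V(b)$.

\emph{Step 1: a pencil of covers.} By Lemma~\ref{L:unif}(4), $s_0$ and $s_1$ become isomorphic on a torsor $P\to U$ under a finite group $H$. The operation $\psi^{|H|}$ sends every representation of $H$ to its dimension. So the bundle on $U$ associated to the regular representation differs from its rank by a torsion class. Hence there is a sum $W$ of regular and trivial representations, with at least one of each, whose associated bundle $W_P$ is free. Let $\dim W=r+1$.

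The action of $H$ on $\PP(W)$ is faithful. Taking general hyperplane sections of $\PP(W)/H$, we find $r$ invariant forms of the same degree $d$ whose common zeros form a finite free $H$-set. Passing to powers, we may assume that $d>\dim U$. Twisting by $P$ turns them into forms $F=(F_1,\dots,F_r)$ on $\PP(W_P)\cong\PP^r_U$. Up to nilpotents, their zero scheme $E$ is a disjoint union of copies of $P$. So $s_0\cong s_1$ over $E$.

By Lemma~\ref{L:slice}, applied $r$ times over $U\times\bA^1$, there are forms $F'=(F_1',\dots,F_r')$ of degree $d$ over $\CC$ such that $V(\lambda F+\mu F')$ is finite over every point of $U$ and every $(\lambda:\mu)\in\PP^1$.

\emph{Step 2: joining $s_0$ to $s_1$.} Consider the family of conics $Q=\{uv=\varepsilon w^2\}\subseteq\PP^2\times\bA^1$. The forms $w$ and $u+v$ have no common zero on $Q$. So
\[
\cZ=V\bigl(wF+(u+v)F'\bigr)\subseteq\PP^r_U\times Q
\]
is a cover of $U\times Q$, and it is proper over $\bA^1_U$. Let $\sigma_0=(0:1:0)$ and $\sigma_1=(1:0:0)$, viewed as sections of $Q\to\bA^1$.

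The conic $\varepsilon=0$ consists of two lines, $\{u=0\}$ through $\sigma_0$ and $\{v=0\}$ through $\sigma_1$. The fibre of $\cZ$ over their common point is $E$. Take $s_0$ over the first line and $s_1$ over the second, and glue them along $E$. By Lemma~\ref{L:unif}(3), the result extends to a uniformization $s$ over $\cZ_B$, for some \'etale neighbourhood $B$ of $\{\varepsilon=0\}$ in $\bA^1_U$. By the same lemma we may refine $B$ so that
\begin{equation}\label{E:ends}
s\cong s_i\quad\text{on the part of $\cZ_B$ over $\sigma_i$},\qquad i=0,1.
\end{equation}

\emph{Step 3: making $\varepsilon$ a unit.} By Lemma~\ref{L:trick} we may shrink $B$ so that it is a marked curve over $U$, with $\varphi$ a unit multiple of some $\varepsilon^k$. Then $U'=V(\varphi-g^n)\subseteq B$ is a cover of $U$ on which $\varepsilon$ is a unit. We claim that for $n$ large it extends to a cover $T'$ of $T$.

The algebra $\cO(B)$ is finite and flat over $\cO(U)[\varphi]$, and modulo $\varphi$ it is $\cO(U)[\varepsilon]/(\varepsilon^k)$. After inverting some element $1+\varphi q(\varphi)$, it is therefore obtained by adjoining $\varepsilon$ subject to one relation
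\[
\varepsilon^k=\sum_{j<k}\frac{\varphi\,q_j(\varphi)}{1+\varphi\,q(\varphi)}\,\varepsilon^j,
\]
where $q$ and the $q_j$ are polynomials over $A[1/g]$. For $n$ large, $g^nq(g^n)$ and the $g^nq_j(g^n)$ come from elements of $gA$. Substituting $\varphi=g^n$ then gives a monic equation over the henselization $A^h$ along $g$. It defines a cover of $\Spec A^h$ that agrees with $U'$ over $A^h[1/g]$. By (H3) we obtain $T'$.

\emph{Step 4: choosing a point of the conic.} Over $U'$ the conic is a projective line, with coordinate $z$ given by $(u:v:w)=(z^2:\varepsilon:z)$. The sections $\sigma_0$ and $\sigma_1$ are $z=0$ and $z=\infty$. Let $Z^\circ\to U'$ be the fibre of $\cZ_B$ over the section $z=(a/b)^m$. It is a cover, it carries the uniformization $s$, and it is defined in $\PP^r_{U'}$ by either of the systems
\[
F'+\varepsilon^{-1}(zF+z^2F')=0,\qquad F'+z^{-1}F+\varepsilon z^{-2}F'=0 .
\]
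For $m$ large, the first system extends over the henselization of $T'$ along $V(a)$, and reduces to $F'=0$ on $V(a)$. Its zero scheme has finite fibres over all closed points, so it is a cover of that henselization. The second system does the same along $V(b)$. By (H3), $Z^\circ$ extends to a cover $Z\to T'$.

Finally, by Lemma~\ref{L:unif}(3), the isomorphism \eqref{E:ends} for $i=0$ extends over an \'etale neighbourhood of $\{z=0\}$ in the $z$-line over $U'$. This neighbourhood does not depend on $m$. By Lemma~\ref{L:hensel}, for $m$ large the point $z=(a/b)^m$ lifts to it over the punctured henselization of $T'$ along $V(a)$. Henselization commutes with finite base change, so $s\cong s_0$ on the punctured henselization of $Z$ along $V(a)$. The same argument with $z^{-1}$ gives $s\cong s_1$ along $V(b)$.
\end{proof}

\subsection{The Induction}

\begin{proof}[Proof of Theorem~\ref{T:cover}]
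We argue by induction on $\dim T$, starting from the empty scheme. At each stage we may replace $T$ by a cover and pull back all the data chosen so far.

By Lemma~\ref{L:unif}(1) there is a dense open set $D(g)$ with a finite \'etale cover that carries a uniformization. Shrinking $D(g)$, we may assume that the order of the isotropy is locally constant on it. By the primitive element theorem, we may also assume that the cover is defined by a monic polynomial on each component. Raising these polynomials to powers makes their degrees equal, and rescaling the variable by a power of $g$ clears their denominators. The resulting polynomial defines a cover of $T$. So we may assume that $D(g)$ itself carries a uniformization.

The scheme $V(g)$ has smaller dimension than $T$. By induction and Proposition~\ref{P:closed}, we may assume that $V(g)=V_1\sqcup\dots\sqcup V_k$, where each $V_i$ has a Zariski neighbourhood $\Omega_i$ with a uniformization $t_i$.

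Suppose that we have a uniformization $s$ over the complement of $V_i\cup\dots\cup V_k$. This is the case for $i=1$. Choose a function $a$ that vanishes on $T\smallsetminus\Omega_i$ and on all $V_j$ with $j\neq i$, and such that $b=1-a$ vanishes on $V_i$. Then $D(ab)\subseteq D(g)\cap\Omega_i$, so Proposition~\ref{P:patch} applies with $s_0=s$ and $s_1=t_i$. It gives a cover $Z$ and a uniformization over $Z_{D(ab)}$.

The henselization of $Z$ along $V(b)$ maps into $\Omega_i$, so $t_i$ is defined on all of it. The henselization along $V(a)$ does not meet the preimage of $V_i$, so $s$ is defined on it away from $V_{i+1}\cup\dots\cup V_k$. By (H3) the three uniformizations glue to one over the complement of the preimage of $V_{i+1}\cup\dots\cup V_k$ in $Z$. Replace $T$ by $Z$. After $k$ such steps we have a uniformization over all of $T$.
\end{proof}

\section{Global Quotients}\label{S:quotients}

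From now on $\cX$ is an affine orbifold of dimension $n$. In particular, it is smooth.

\subsection{Smoothness of the Ordering Cover}
The next proposition parallels the smoothness of Galois closures of generic projections of surfaces; see~\cite{MT,Li}. In that setting the low dimension keeps the fibres curvilinear. Here the marked curve does so in every dimension.

\begin{prop}\label{P:smooth}
Let $(C,\varphi)$ be a marked curve over $X$. For $m$ large and $h\in\cF_{2n+2}$ general, the cover $Z_h=V(\varphi^m+h)$ of $X$ is generically \'etale, and the stack $\cX\times_X\Ord(Z_h)$ is smooth.
\end{prop}

\begin{proof}
Write $\cF=\cF_{2n+2}$, and regard it as an affine space. By Lemma~\ref{L:perturb}, applied over $X\times\cF$, the $Z_h$ form a cover of $X\times\cF$ when $m$ is large. Let $O$ be its ordering cover. Since $\cF$ contains the constants, a general $Z_h$ is reduced over a given point of $X$. Hence it is generically \'etale.

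We first show that for general $h$, every fibre $\sum m_q\,q$ of $Z_h$ satisfies $\sum(m_q-1)\le n$. Otherwise some fibre contains a divisor supported on $s\le n+1$ points and of degree $n+1+s$. Such divisors depend on at most $n+s$ parameters, and each imposes $n+1+s$ independent conditions on $h$. This proves the bound. It follows that the part of any fibre supported at its multiple points has length at most $2n$.

We next show that $O\to X$ is smooth at all points over a pair $(x,h)$ for which this length is at most $2n$. Choose a relative analytic coordinate $y$ on $C$ at each multiple point $q$. By Weierstrass preparation, the universal divisor is given near $q$ by a monic polynomial in $y$ of degree $m_q$. Its coefficients define a map of germs
\[
X\times\cF\longrightarrow X\times\prod_q\CC^{m_q}.
\]
The differential of this map along $\cF$ is restriction to the multiple part of the fibre, followed by division by a unit. It is surjective, so the map is smooth. Locally, $O$ is the pullback along this map of the map from roots to coefficients, since the simple points contribute only local isomorphisms. So $O$ is locally smooth over the product of $X$ with the space of roots, and hence over $X$.

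Let $O^\circ$ be the smooth locus of $O\to X$. We have shown that it contains $\Ord(Z_h)$ for general $h$. The stack $\cX\times_XO^\circ$ is smooth over $\cX$, and hence over $\CC$. By generic smoothness, its general fibre over $\cF$ is smooth. That fibre is $\cX\times_X\Ord(Z_h)$.
\end{proof}

\subsection{Proof of the Main Results}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Theorem~\ref{T:cover}, some cover of $X$ carries a uniformization. Apply Theorem~\ref{T:moving} with $V=T=X$. The resulting $C'$ is a marked curve over $X$ that carries a uniformization. Choose $Z_h\subseteq C'$ as in Proposition~\ref{P:smooth}, let $k$ be its degree, and put
\[
X'=\Ord(Z_h),\qquad \cY=\cX\times_X[X'/S_k].
\]
The stack $\cY$ is the quotient of the smooth stack $\cX_{X'}$ by $S_k$. Its coarse space is $X'/S_k=X$, and $\cY\to\cX$ is an isomorphism wherever $Z_h$ is \'etale.

Pulling back along $p_1\colon X'\to C'$ gives a uniformization $Y_0\to\cX_{X'}$. Thus $Y_0$ is a smooth affine scheme, and $Y_0\to\cY$ is finite \'etale of degree $M=N\cdot k!$. The orderings of its fibres form an $S_M$-torsor $Y_1\to\cY$. This torsor is finite \'etale over $Y_0$, so it is also a smooth affine scheme. Let $Y$ be a connected component of $Y_1$, and let $\Gamma\subseteq S_M$ be its stabilizer. Since $\cY$ is connected, $\cY\cong[Y/\Gamma]$. This proves (1) and (2).

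For (3), let $(\tU,G)$ be a small chart centred at $x$, and let $x'\in X'$ lie over $x$. The stabilizer $R$ of $x'$ in $S_k$ is a product of symmetric groups. Take for $\tU'$ the component of $\tU\times_XX'$ through $x'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
Let $\cX$ be an orbifold with underlying variety $X$. If $X$ is affine, Theorem~\ref{T:main} applies directly. If $X$ is quasi-projective, Jouanolou's construction~\cite{J} gives a bundle of affine spaces $J\to X$ with $J$ affine. Then $\cX\times_XJ$ is an affine orbifold with underlying variety $J$.
\end{proof}

\begin{rmk}
By Theorem~\ref{T:main}(2), the kernel $K$ of the action of $\Gamma$ on $Y$ is the generic isotropy group of $\cX$. So after the reflections in (3) have been added, the abstract embeddings of~\cite{PST} can be taken to be elements of $\Gamma$, and the concrete embeddings to be their images in $\Gamma/K$. The second orbifold of Example~\ref{E:two} shows that the reflections cannot be dispensed with.
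\end{rmk}

\end{document}
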